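# The hitting-time sandwich theorem for random regular graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the hitting-time sandwich conjecture of Behague, Il'kovič and Montgomery. For every $d=d(n)$, a uniformly random $d$-regular graph can be coupled with the random graph process so that, with high probability, it contains the last graph of maximum degree at most $d$ and is contained in the first graph of minimum degree at least $d$. This is the best possible form of the Kim–Vu sandwich conjecture, and it holds for all degrees.

## 1. Introduction

Let $G_d(n)$ be a uniformly random $d$-regular graph on $[n]$, where $dn$ is even. We write *whp* for "with probability $1-o(1)$". Kim and Vu [9] conjectured that for $d\gg\log n$ there are $p_\pm\sim d/n$ and a coupling in which whp
$$G(n,p_-)\subseteq G_d(n)\subseteq G(n,p_+).$$
Such a coupling transfers all monotone properties at once. For example, Perarnau and Petridis [12] observed that a bipartite version would give their Erdős–Rényi-type matching theorem directly.

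The previous results are as follows.

* The lower inclusion was proved in [9] for $\log n\ll d\ll n^{1/3}/\log^2n$, and extended to $d=o(n)$ by Dudek, Frieze, Ruciński and Šileikis [2].
* Gao, Isaev and McKay [6] proved both inclusions for $\min(d,n-d)\gg n/\sqrt{\log n}$. Klimošová, Reiher, Ruciński and Šileikis [10], motivated by [12], treated biregular graphs and reached $(n\log n)^{3/4}$. Gao, Isaev and McKay [7] reached $\log^4n$.
* Behague, Il'kovič and Montgomery [1] proved the Kim–Vu conjecture, with $p_\pm=(1\pm\eta)d/n$ for fixed $\eta>0$ and $d\ge C(\eta)\log n$.
* For $d=o(\log n)$, Gao, Isaev and Pérez-Giménez [8] obtained $p_+=(1+\eta)\log n/n$ for even $n$ and $p_+=(2+\eta)\log n/n$ for odd $n$. For $d=O(\log n)$ they obtained $p_+=O(\log n/n)$.

The authors of [1] conjectured that vertex degrees are the only obstruction to sandwiching, in an exact hitting-time sense. We prove their conjecture. The *random graph process* $G_0\subset G_1\subset\cdots$ adds the edges of $K_n$ in a uniformly random order.

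**Theorem 1.** *Let $1\le d=d(n)\le n-1$ with $dn$ even. The random graph process can be coupled with $G\sim G_d(n)$ so that whp, for every $i$,*
$$\Delta(G_i)\le d\ \Longrightarrow\ G_i\subseteq G,\qquad\qquad \delta(G_i)\ge d\ \Longrightarrow\ G\subseteq G_i .$$

The converse implications are trivial, so neither side can be improved by a single edge.

**Corollary 2.** *(i) For all $d(n)$ and $p(n)$, the maximum of $\Pr(G_d(n)\subseteq G(n,p))$ over all couplings is $\Pr(\delta(G(n,p))\ge d)+o(1)$. The maximum of $\Pr(G(n,p)\subseteq G_d(n))$ is $\Pr(\Delta(G(n,p))\le d)+o(1)$.*

*(ii) Suppose $\min(d,n-d)\gg\log n$, and let $np_\pm=d\pm c\sqrt{d(1-d/n)\log n}$ with $c>0$ fixed. If $c>\sqrt2$, both inclusions can be achieved simultaneously whp. If $c<\sqrt2$, neither can.*

Part (i) is immediate from Theorem 1. Part (ii) follows from Theorem 1 and Lemmas 3 and 4 below.

**Method.** We reveal the edges of $G$ by a race between exponential clocks, whose initial values give the random graph process. An edge whose ends both have atypical degree would accumulate two deviations, which is too much. So as soon as a vertex becomes slightly atypical, we reveal its whole neighbourhood (Section 6). The race stops when all remaining degrees are $o(\log n)$, and the remainder is embedded in a very sparse random graph (Section 5). This gives the required sandwich except at a few extreme vertices. A measure-preserving exchange then transfers their extreme values to vertices that were coupled exactly at the start (Section 3).

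Sequential couplings go back to [9, 2, 6], and a separate round for the remainder appears in [7]. Switchings are due to McKay [11]. From [1] we take the observation that most completions of a partly revealed regular graph inherit its typical properties. Random perfect matchings and Strassen's theorem were used for sandwiching in [8]. No earlier sandwich theorem is used.

## 2. Preliminaries

The case $d=n-1$ is trivial. By taking complements and reversing time, we may assume $1\le d\le(n-1)/2$. Put
$$L=\log n,\qquad p=\frac dn,\qquad s=\sqrt{dL}+L,\qquad \varepsilon=\frac{s}{n\sqrt{\log L}} .$$
Passing to subsequences, we assume that $p$, $d/L$ and $d$ have limits in $[0,\infty]$. We also assume that each of the inequalities $d\le L^{0.95}$ and $d\le L^3$ holds always or never. The letters $c,C$ denote positive constants.

Two laws are *close* if their total variation distance is $o(1)$. By maximal coupling, it suffices to construct a coupling whose marginals are close to the required ones.

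Give the pairs $e$ of $[n]$ independent uniform weights $U_e\in[0,1]$. Their order defines the random graph process. The *row* of $v$ consists of the $n-1$ weights at $v$, and $U_v^{(k)}$ is its $k$-th smallest entry. Set
$$\tau_-=\min_vU_v^{(d+1)},\qquad \tau_+=\max_vU_v^{(d)} .$$
We must arrange that whp all edges of $G$ have weight at most $\tau_+$ and all non-edges have weight at least $\tau_-$.

A *read-2 sum* is a sum of indicator functions of independent variables in which each variable affects at most two indicators.

**Lemma 3.** *If $Z$ is a read-2 sum with $\mathbb EZ\le\mu$, then for $z>0$,*
$$\Pr(|Z-\mathbb EZ|\ge z)\le2\exp\big(-\tfrac z4\log(1+z/\mu)\big).$$

*Proof.* Finner's inequality [3] states that $\mathbb E\prod f_i\le\prod(\mathbb Ef_i^2)^{1/2}$ for nonnegative functions with this dependence structure. Hence $\mathbb Ee^{tZ/2}\le\exp(\frac12(e^t-1)\mathbb EZ)$ for all real $t$. Apply the Poisson Chernoff bounds to $Z/2$. ∎

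**Lemma 4.** *There are continuous increasing bijections $I_\pm$ of $(0,\infty)$ such that, for fixed $y>0$ and $n'=n-O(1)$,*
$$\Pr\big(\mathrm{Bin}(n',p+ys/n)<k\big)=n^{-I_+(y)+o(1)}\quad\text{if }1\le k=d+o(s),$$
$$\Pr\big(\mathrm{Bin}(n',pe^{-ys/d})\ge k\big)=n^{-I_-(y)+o(1)}\quad\text{if }k=d+1+o(\min(d,s)).$$

*Proof.* These are the standard binomial tail asymptotics given by Stirling's formula. The functions are as follows.

* If $d/L\to\infty$, then $I_\pm(y)=y^2/(2-2\lim p)$.
* If $d/L\to a\in(0,\infty)$, put $a'=1+\sqrt a$ and $g(\mu)=\mu-a-a\log(\mu/a)$. Then $I_+(y)=g(a+a'y)$ and $I_-(y)=g(ae^{-a'y/a})$.
* If $d/L\to0$, then $I_+(y)=y$ and $I_-(y)=y\lim(1+1/d)$. ∎

A random subset $R$ of a finite set is *$\kappa$-spread* if $\Pr(S\subseteq R)\le\kappa^{|S|}$ for all $S$.

**Lemma 5.** *Let $R$ be $\kappa$-spread with $|R|\le m$, where $m\ge2$. Let $D$ contain each element independently with probability $p'$, where $\kappa\log m=o(p')$. Then there is a coupling in which $R\subseteq D$ whp.*

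*Proof.* Frankston, Kahn, Narayanan and Park [4] proved the following. If a family of sets of size at most $m$ supports a $\kappa'$-spread law, then a binomial set of density $C\kappa'\log m$ contains a member of the family with probability at least $1/2$.

Let $\eta\to0$ slowly. If $\Pr(R\in\mathcal A)>\eta$, then $R$ conditioned on $\mathcal A$ is $(\kappa/\eta)$-spread. The set $D$ dominates a union of $\lceil\log_2(1/\eta)\rceil$ independent binomial sets of density $C(\kappa/\eta)\log m$. Thus, for every family $\mathcal A$,
$$\Pr(R\in\mathcal A)\le\Pr(D\text{ contains a member of }\mathcal A)+\eta .$$
By Strassen's theorem [13], this condition is equivalent to the existence of a coupling with $\Pr(R\not\subseteq D)\le\eta$. ∎

## 3. From an approximate sandwich to the exact one

Define
$$k_+=d+\Big\lceil \frac{s}{\sqrt{\log\log L}}\Big\rceil,\qquad k_-=\begin{cases}d+1,&d\le L^{0.95},\\ d-\lceil3sL^{-0.1}\rceil,&d>L^{0.95},\end{cases}\qquad t_v^\pm=U_v^{(k_\pm)} .$$
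These ranks satisfy the hypotheses of Lemma 4. For fixed $\alpha<1$, define $q_\pm(\alpha)$ by
$$\Pr(t_v^+>q_+(\alpha))=\Pr(t_v^-<q_-(\alpha))=n^{\alpha-1}.$$
With $y_\pm(\alpha)=I_\pm^{-1}(1-\alpha)$, Lemma 4 gives
$$q_+(\alpha)=p+(y_+(\alpha)+o(1))\frac sn,\qquad q_-(\alpha)=p\,e^{-(y_-(\alpha)+o(1))s/d}.\tag{1}$$
The functions $y_\pm$ are continuous and strictly decreasing. We can therefore fix $\gamma\in(0,0.01)$ so small that, for large $n$,
$$q_+(0.1)+q_-(4\gamma)-q_-(-\gamma)<q_+(4\gamma),\qquad q_-(0.1)\,\frac{q_+(4\gamma)}{q_+(-\gamma)}>q_-(4\gamma).\tag{2}$$

Let $W_j=[p-jC_0s/n,\ p+jC_0s/n]$. By Chernoff's bound, we can choose the constant $C_0\ge1$ so that, with probability at least $1-n^{-3}$, all entries of a given row with ranks between $\min(k_-,d)$ and $k_+$ lie in $W_1$. Whp this holds for every row, and we use this without further mention. Also $q_\pm(\alpha)\in W_1$ for $-1\le\alpha\le0.1$.

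Independently of $U$, take a uniformly random ordering $x_1,\dots,x_n$ of $[n]$ and an independent $K\sim\mathrm{Bin}(n,n^{-0.99})$. We use the following terms.

* The vertices of $X=\{x_1,\dots,x_K\}$ are *reserved*.
* A vertex $v$ is *ordinary* if $t_v^+\le q_+(0.1)$ and $t_v^-\ge q_-(0.1)$.
* It is *high* if $t_v^+>q_+(\gamma)$, *low* if $t_v^-<q_-(\gamma)$, and *extreme* if it is high or low.
* It is *special* if it is reserved or extreme.
* A pair $e$ is a *link* if $U_e\in W_8$.

**Lemma 6.** *Whp the following hold.*

*(i) Every reserved vertex is ordinary, no link lies inside $X$, and no vertex violates both inequalities defining "ordinary".*

*(ii) A vertex with at least one link to a special vertex has at most two such links, and is ordinary whatever values are assigned to these links.*

*In particular, no link joins two special vertices.*

*Proof.* A pair is a link with probability $O(s/n)\le n^{-1/2+o(1)}$. The two violations in (i) are negatively correlated, by Harris's inequality. So (i) follows from union bounds.

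For (ii), fix distinct vertices $v,u_1,\dots,u_j$ with $1\le j\le3$, and condition on the weights among them. Put $q=q_-(0.1)$ and $\vartheta=n^{1/(d+1)}$. Let $\ell_i$ count the conditioned weights at $u_i$ that are below $q$.

Then $u_i$ is special with probability at most $n^{-0.99+o(1)}\vartheta^{\ell_i}$. The probability that some choice of the weights $U_{vu_i}$ makes $v$ non-ordinary is at most $n^{-0.9+o(1)}\vartheta^j$. Both bounds follow from Lemma 4, except for the bounds on $t^-$ when $d$ is constant. There we use $\Pr(\mathrm{Bin}(n',z)\ge k)=\Theta((nz)^k)$, valid for fixed $k\ge0$ and $nz\le1$. These $j+1$ events are conditionally independent.

Now average over the conditioned weights, requiring each $vu_i$ to be a link. Each pair $vu_i$ contributes a factor
$$O\big(s/n+\min(q,s/n)\,\vartheta\big)\le n^{-0.45+o(1)}/\vartheta,$$
and each pair $u_iu_{i'}$ contributes at most $1+q\vartheta^2=n^{o(1)}$. To see these bounds, note that $\vartheta=n^{o(1)}$ if $d\to\infty$, while $q=n^{-1-0.9/(d+1)+o(1)}$ if $d$ is constant.

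The expected number of violations with $j\in\{1,2\}$ links is therefore at most $n^{0.1-0.44j+o(1)}$. The expected number of vertices with three links to special vertices is at most $n^{1-1.32+o(1)}$. ∎

Sections 4–6 prove the following approximate sandwich.

**Proposition 7.** *There are $\rho\ge1$ with $\log\rho=o(s/d)$, and a coupling of $(U,(x_i),K)$ with a graph $G$ whose law is close to $G_d(n)$, such that whp:*

*(a) the edges of $G$ at each reserved vertex are its $d$ lightest pairs;*

*(b) every edge $uv$ avoiding $X$ satisfies $U_{uv}\le\max(t_u^+,t_v^+,q_+(0.1))$;*

*(c) every non-edge $uv$ avoiding $X$ satisfies $\rho\, U_{uv}\ge\min(t_u^-,t_v^-,q_-(0.1))$.*

### Proof of Theorem 1 from Proposition 7

We keep $G$ and modify $U$. To *reset* $t_v^\pm$ from its current value $t$ to $y$ means to apply to the row of $v$ the piecewise linear map $\phi$ with $\phi(0)=0$, $\phi(t)=y$ and $\phi(1)=1$. This map is increasing, and
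$$|\phi(z)-z|\le|y-t|,\qquad \phi(z)/z\text{ lies between }1\text{ and }y/t .\tag{3}$$

Let $\nu_\pm$ be the law of $t_v^\pm$. Given an order statistic $t$ of a row, the smaller entries are independent and uniform on $[0,t]$, and the larger ones on $[t,1]$. Hence, if $y\sim\nu_\pm$ is independent of $U$, exchanging the values of $t_v^\pm$ and $y$ by a reset preserves the law of $(U,y)$.

Put $J_+=(q_+(4\gamma),q_+(\gamma)]$ and $J_-=[q_-(\gamma),q_-(4\gamma))$. Let $Y^\pm=\{v:t_v^\pm\in J_\pm\}$ and $b=n^{4\gamma}-n^\gamma$, so that $\nu_\pm(J_\pm)=b/n$.

Let $u_1<\dots<u_m$ be the extreme vertices. Give $u_i$ the sign $\iota_i=+$ if it is high and $\iota_i=-$ if it is low. By Lemma 3 and a union bound, whp
$$m\le3n^\gamma\le K,\qquad |Y^\pm|\le b+b^{2/3},\qquad t_v^+\le q_+(-\gamma)\ \text{ and }\ t_v^-\ge q_-(-\gamma)\ \text{ for all }v .$$
Work on the event that these bounds and the conclusions of Lemma 6 and Proposition 7 hold. Outside this event set $U^*=U$.

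For $i=1,\dots,m$ in turn, sample $y_i$ from $\nu_{\iota_i}$ conditioned on $J_{\iota_i}$. Reset $t^{\iota_i}_{u_i}$ to $y_i$, and then reset $t^{\iota_i}_{x_i}$ to the former value of $t^{\iota_i}_{u_i}$. Call the resulting weights $U^*$.

**Effect of the resets.** A reset between two values in $W_1$ moves each weight by at most $2C_0s/n$, and each weight is moved at most twice. There are no links between special vertices. It follows by induction that every reset is between values in $W_1$, that non-links stay outside $W_4$ on their original side, and that resetting one special vertex does not change $t^\pm$ at another.

By Lemma 6(ii), each non-special vertex either keeps its values $t^\pm$ or remains ordinary. By (2) and (3), the other statistic of $u_i$ does not reach $q_\pm(4\gamma)$. The other statistic of $x_i$ moves away from its threshold. Consequently $U^*$ lies in the following event:

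> $\mathcal C(u,\iota,x)$: the extreme vertices are exactly $x_1,\dots,x_m$, with unique signs $\iota_1,\dots,\iota_m$; each $u_i$ lies in $Y^{\iota_i}$; and $|Y^\pm|\le b+2b^{2/3}$.

**The law of $U^*$.** For fixed sequences $u,\iota,x$ of length $m$, the transformation is a composition of $2m$ exchanges. It preserves the product of the law of $U$ with $\bigotimes_i\nu_{\iota_i}$. The actual law of $(y_i)$ has density at most $(n/b)^m$ with respect to $\bigotimes_i\nu_{\iota_i}$. The sequence $x$ has probability $1/(n)_m$, where $(n)_m$ is the falling factorial. So for every measurable $\mathcal A$,
$$\Pr(U^*\in\mathcal A)\le o(1)+\sum_{m\le3n^\gamma}\ \sum_{u,\iota,x}\frac{(n/b)^m}{(n)_m}\Pr\big(U\in\mathcal A\cap\mathcal C(u,\iota,x)\big).$$
A given weight vector determines $m$ and lies in at most $(b+2b^{2/3})^m$ of the events $\mathcal C(u,\iota,x)$. Indeed, the triple is determined by assigning to each extreme vertex its partner in $Y^\pm$. Since $m^2/n\to0$ and $mb^{-1/3}\to0$, the right side is at most $\Pr(U\in\mathcal A)+o(1)$, uniformly in $\mathcal A$. Thus the laws of $U^*$ and $U$ are close.

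**The sandwich.** The $d$ lightest pairs at a reserved vertex are unchanged, because its own reset is increasing and its pairs to other special vertices are non-links. By (a), all pairs meeting $X$ therefore satisfy the required inequalities for $U^*$.

For a pair $e$ avoiding $X$, we claim that
$$e\in G\ \Rightarrow\ U_e^*\le q_+(\gamma),\qquad\qquad e\notin G\ \Rightarrow\ U_e^*\ge q_-(\gamma)/\rho .\tag{4}$$
If neither end is extreme, the weight is unchanged and (b), (c) give (4). If $e$ is a non-link, then (b), (c) and $p\log\rho=o(s/n)$ show that $U_e$ is below $W_8$ for an edge and above $W_8$ for a non-edge. Again (4) follows.

In the remaining case $e=uv$ is a link, $u$ is extreme and $v$ is ordinary.

* Suppose $u$ is high. An edge has $U_e\le t_u^+$, and $t_u^+$ is reset to at most $q_+(\gamma)$. A non-edge has $\rho U_e\ge q_-(0.1)$, so $\rho U_e^*>q_-(4\gamma)$ by (2) and (3).
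* Suppose $u$ is low. An edge has $U_e\le q_+(0.1)$, so $U_e^*<q_+(4\gamma)$ by (2) and (3). A non-edge has $U_e^*\ge\phi(t_u^-/\rho)\ge q_-(\gamma)/\rho$.

This proves (4).

Finally, by (1) and Lemma 4, the events $U_v^{(d)}>q_+(\gamma)$ and $U_v^{(d+1)}<q_-(\gamma)/\rho$ each have probability $n^{\gamma-1+o(1)}$. By Lemma 3, whp each occurs at some vertex. Thus whp $\tau_+>q_+(\gamma)$ and $\tau_-<q_-(\gamma)/\rho$. The same holds for $U^*$, since its law is close to that of $U$. Together with (4), this proves Theorem 1. ∎

## 4. Edge probabilities in a partly revealed graph

A *completion* of a graph $F$ is a $d$-regular graph $G\supseteq F$ on $[n]$. When $F$ has a completion, write
$$r_v=d-\deg_F(v),\qquad N=\sum_vr_v,\qquad\Delta=\max_vr_v .$$
For $e\notin F$, let $\pi_e$ be the proportion of completions that contain $e$.

Let $\bar A_G$ be the adjacency matrix of the complement of $G$, and let $J$ be the all-ones matrix. Write
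$$\bar A_G=\theta J+H_G,\qquad\theta=(n-1-d)/n\ge1/3 .$$
Then $H_G\mathbf 1=0$, the entries of $H_G$ lie in $[-1,1]$, and its rows have $\ell^1$-norm at most $2(d+1)$.

For $G\sim G_d(n)$, the operator norm satisfies
$$\Pr(\|H_G\|>n^{2/3})\le e^{-n}.\tag{5}$$
To prove this, let $A$ be the adjacency matrix of $G(n,d/(n-1))$. Hoeffding's inequality on a $1/4$-net of the unit sphere gives
$$\Pr(\|A-\mathbb EA\|>n^{2/3}/2)\le2\cdot9^ne^{-n^{4/3}/16}.$$
This binomial graph is $d$-regular with probability at least $n^{-n-2}$. Indeed, $dn/2$ is its most likely number of edges, and the regular sequence is the most likely degree sequence with that sum. For the latter fact, suppose $d_u\ge d_v+2$, and fix everything except how the other vertices adjacent to exactly one of $u,v$ are divided between them. Moving one unit of degree from $u$ to $v$ does not decrease the resulting binomial coefficient. Conditioning on regularity gives (5), since then $\|H_G+A-\mathbb EA\|\le2$.

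Call $F$ *pseudorandom* if it has a completion and at most an $n^{-10}$ proportion of its completions have $\|H_G\|>n^{2/3}$.

**Switchings.** Fix $uv\notin F$ and a constant $j\ge2$. For a completion $G$, let $R$ denote both $G\setminus F$ and its adjacency matrix. A *switching* exchanges edges and non-edges along a closed trail of length $2j+2$ through $uv$ that alternates between edges of $R$ and non-edges of $G$. The number of switchings is
$$\begin{aligned}f(G)&=(\bar A(R\bar A)^j)_{uv}-O(\Delta N^{j-1})&&\text{if }uv\in G,\\ g(G)&=(R(\bar AR)^j)_{uv}-O(r_ur_v\Delta N^{j-2})&&\text{if }uv\notin G.\end{aligned}\tag{6}$$
Here the matrix entries count alternating walks. A walk can fail to give a trail only if one of its $j$ (respectively $j-1$) interior $R$-edges meets another $R$-edge of the closed walk, which gives the error terms. Switchings are reversible, so
$$\sum_{G\ni uv}f(G)=\sum_{G\not\ni uv}g(G).\tag{7}$$

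**Lemma 8.** *Let $F$ be pseudorandom with $N\ge\Delta n/2>0$. Suppose $\|H_Gr\|_\infty\le\kappa N$ for every completion $G$, where $1/n\le\kappa=o(1)$. Then for $uv\notin F$,*
$$\pi_{uv}=(1+O(\kappa))\frac{r_ur_v}{\theta N+r_ur_v}.$$
*If $d=o(n)$, one can always take $\kappa=O(d/n)$, which gives $\pi_{uv}=(1+O(d/n))r_ur_v/N$.*

*Proof.* We may assume $r_ur_v\ge1$. Take $j=6$ and substitute $\bar A=\theta J+H$ in (6). The terms using only $J$ are $\theta^7N^6$ and $\theta^6r_ur_vN^5$.

A term using both $H$ and $J$ contains $HRJ$ or $JRH$. The entries of these matrices have absolute value at most $\kappa N$, whereas $JRJ=NJ$. Bounding every other $H$ entrywise by $J$ shows that such a term is $O(\kappa)$ times the main term.

If $\|H\|\le n^{2/3}$, the terms using only $H$ are at most $n^{14/3}\Delta^6$ and $\sqrt{r_ur_v}\,n^4\Delta^5$ in absolute value. Both are $O(1/n)$ times the main term. For the exceptional completions use $f\le N^6$ and $g\le r_ur_vN^5$. Now (7) gives
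$$\pi_{uv}=(1+O(\kappa))(1-\pi_{uv})\frac{r_ur_v}{\theta N}+O(n^{-10}),$$
which implies the formula. The last assertion follows from $\|H_Gr\|_\infty\le2(d+1)\Delta$. ∎

## 5. Embedding a sparse remainder

**Proposition 9.** *Let $F$ be pseudorandom, with $1\le\Delta\le L^{0.95}$ and $N\ge(1-L^{-0.1})\Delta n$. Let $\Pi_v\ge0$ be integers such that $\Pi_v\ge n\varepsilon/8$ whenever $r_v>0$. Form $D_1$ by joining each $v$ to $\Pi_v$ independent uniform vertices, ignoring loops. Let $D_2\sim G(n,1-e^{-\varepsilon/2})$ be independent of $D_1$.*

*Then $(D_1,D_2)$ can be coupled with a graph $R$ so that $F\cup R$ is close in law to a uniform completion of $F$, and $R\subseteq D_1\cup D_2$ whp.*

### Proof for $d>L^3$

We show that $R=G\setminus F$ is $O(\Delta/n)$-spread when $G$ is a uniform completion. Lemma 5 then embeds $R$ in $D_2$, because $\Delta L=o(n\varepsilon)$.

Any two completions differ by at most $2\Delta$ pairs at each vertex, so all completions have $\|H_G\|\le2n^{2/3}$. Fix a set $S$ disjoint from $F$ and contained in some completion $G'$. We condition on the edges of $S$ one at a time. Let $r'$ and $N'$ be the current residual degrees and their sum, and suppose $N'\ge n^{0.9}$.

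Call $u$ *free* if $(\bar A_{G'}r')_u\ge N'/4$. A non-free vertex has $|(H_{G'}r')_u|\ge N'/12$. As $\|r'\|_2^2\le\Delta N'$, at most $\sqrt n$ vertices are non-free.

Suppose $u$ and $v$ are free. For any current completion $G$, with remainder $R'$, the vectors $R'\bar A_G\mathbf 1_u$ and $R'\bar A_G\mathbf 1_v$ have entries in $[0,\Delta]$. Their sums lie between $N'/4-\Delta^2$ and $N'$. So with $j=2$ in (6),
$$f\ge\theta N'^2/25-O(n^{2/3}\Delta N')\ge cN'^2,\qquad g\le\Delta^2N' .$$
By (7), the conditional probability of $uv$ is at most $C\Delta^2/N'$. If $i$ successive edges have free ends, their joint probability is thus at most
$$\prod_{a=0}^{i-1}\frac{C\Delta^2}{N-2a}\le\Big(\frac{eC\Delta^2}{N}\Big)^i .$$

If $|S|\le N/100$, every vertex is always free, since $(\bar A_{G'}r')_u\ge N'-(d+1)\Delta\ge N'/4$. If $|S|>N/100$, we can keep choosing an edge of $S$ with free ends until at most $n^{0.9}$ edges remain, since $S$ has maximum degree at most $\Delta$. Ignoring the remaining edges loses a factor at most $n^{n^{0.9}}\le2^{|S|}$. This proves the spread bound. ∎

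### Proof for $d\le L^3$

Give each vertex $v$ the *points* $(v,1),\dots,(v,r_v)$. Let $\Omega$ be the set of pairings of these $N$ points. A pair in a pairing is *defective* if it projects to a loop, to an edge of $F$, or to the same vertex pair as another pair of the pairing. Let $\Omega_0$ be the set of pairings without defective pairs. A uniform member of $\Omega_0$ projects to the remainder of a uniform completion.

**Step 1: a uniform pairing inside $D_1$.** Extend the random choices of each vertex $u$ to an infinite list, and give each entry an independent uniform label in $[\Delta]$. Each point of $u$ in turn reads new entries of this list until it has found two distinct points other than itself. This generates the random 2-out graph on the $N$ points.

Each entry is rejected with conditional probability at most $2L^{-0.1}$. Put $k=\lceil n\varepsilon/8\rceil\ge L/(8\sqrt{\log L})$. The probability that $u$ reads more than $k$ entries is at most
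$$2^k(2L^{-0.1})^{k-2\Delta}=n^{-\omega(1)}.$$
So whp the 2-out graph projects into $D_1$, apart from loops.

Frieze [5] proved that the random 2-out graph on an even number of vertices whp has a perfect matching. Let $M$ be a uniformly chosen such matching, or a uniform member of $\Omega$ if there is none. By symmetry, $M$ is uniform on $\Omega$. The expected size of its set $Q$ of defective pairs is $O(d\Delta)$, so whp $|Q|\le L^5$.

**Step 2: repair.** Put $\ell=\lceil L\rceil$. For each $ab\in Q$, with $a<b$ in a fixed order, choose independent uniform points $c_1,\dots,c_\ell$. Let $c_i'$ be the $M$-partner of $c_i$. Replace $ab,c_1c_1',\dots,c_\ell c_\ell'$ by
$$bc_1,\quad c_1'c_2,\quad\dots,\quad c_{\ell-1}'c_\ell,\quad c_\ell'a .$$
Call the result $M'$. The repair *succeeds* if $|Q|\le L^5$, all removed pairs are distinct, and $M'\in\Omega_0$.

If $|Q|\le L^5$, there are $O(L^6)$ new pairs. Each has a uniform end independent of its other end, and among any two new pairs one uses a random choice that the other does not. A union bound therefore gives conditional failure probability $L^{O(1)}/n$.

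We show that $M'$ is close to uniform on $\Omega_0$. Fix $M_0\in\Omega_0$ and a possible defect set $Q_0$ of size $j\le L^5$. A repair with $Q=Q_0$ and $M'=M_0$ is determined by the points $c_1',\dots,c_{\ell-1}'$ for each defective pair. Therefore
$$\Pr(\text{success},\ Q=Q_0,\ M'=M_0)\le\frac{N^{(\ell-1)j}}{|\Omega|N^{\ell j}}=\frac{N^{-j}}{|\Omega|}.\tag{8}$$

Conversely, fix $Q_0$, choose $M_0\in\Omega_0$ and these $(\ell-1)j$ points uniformly, and undo the repair. By Lemma 8, with probability $1-L^{O(1)}/n$ no pair of $M_0$ joins two vertices that meet $Q_0$. By the same union bound as before, whp the pairs removed from $M_0$ are distinct and the restored pairs $c_ic_i'$ are not defective. The resulting pairing then has defect set exactly $Q_0$. Hence, uniformly in $Q_0$,
$$\Pr(Q=Q_0)\ge(1-o(1))\,|\Omega_0|\,N^{-j}/|\Omega| .$$
Summing (8) over $Q_0$ now gives $\Pr(\text{success},\ M'=M_0)\le(1+o(1))/|\Omega_0|$ for every $M_0$. As the repair succeeds whp, $M'$ is close to uniform.

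**Step 3: the new pairs inside $D_2$.** Condition on everything in Step 1. We claim that the set of new pairs, taken to be empty on failure, is $(e^2/N)$-spread.

Take a set $S$ that can be contained in it, and add all pairs of $M$ that meet $S$. This gives alternating paths and cycles. Consider a component containing $i$ pairs of $S$.

* A path containing a defective pair determines $i$ of the random choices.
* Any other path determines $i+1$ choices once its position and direction are specified. There are at most $2\ell L^5\le N$ ways to specify them.
* A cycle has $i=\ell+1$ and determines $\ell$ choices. Here $N^{-\ell}\le(e^2/N)^i$, because $N\le n^2$.

In a successful repair, different components determine different choices. This proves the claim.

There are at most $L^7$ new pairs, and $(\log L)/N=o(\varepsilon/\Delta^2)$. By Lemma 5, the new pairs whp lie in a binomial set of point pairs of density $1-e^{-\varepsilon/(2\Delta^2)}$. The projection of this set, without loops, can be coupled inside $D_2$. The law of $D_2$ does not depend on the conditioning, so $D_2$ is independent of $D_1$. Let $R$ be the projection of $M'$. ∎

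## 6. The race

Besides $(x_i)$ and $K$, take independent variables $\Pi_v\sim\mathrm{Poisson}(n\varepsilon/4)$ and $\zeta_v$ uniform on $[0,n^{-10}]$. Call all these variables the *marks*. A vertex is *deficient* if $\Pi_v<n\varepsilon/8$. This has probability at most $\exp(-L^{0.9})$.

We now use independent $\mathrm{Exp}(1)$ weights $E_e$, independent of the marks. Put
$$\lambda=-\log(1-p),\qquad\hat q=-\log(1-q_-(0.1))\le\lambda,\qquad h=\lceil n\varepsilon\rceil .$$
Let $\hat W_j$ be the image of $W_j$ under $z\mapsto-\log(1-z)$. Lemma 6 and the defining property of $W_1$ apply to the uniform weights $1-e^{-E_e}$.

**Proposition 10.** *The weights $E$ and the marks can be coupled with a random graph $F$ whose uniform completion has law $G_d(n)$, so that the following hold whp, for some deterministic $\rho\ge1$ with $\log\rho=o(s/d)$.*

*(R0) $F$ and $(\Pi_v)$ satisfy the hypotheses of Proposition 9.*

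*(R1) The edges of $F$ at each reserved vertex are its $d$ lightest pairs.*

*(R2) Each $e\in F$ avoiding $X$ has $E_e\le\lambda$, or has an end $u$ with $E_e\le E_u^{(d+h)}+\varepsilon$.*

*(R3) Each $e\notin F$ avoiding $X$ has an end $u$ with $\rho E_e\ge\min(E_u^{(k_-)},\hat q)$.*

### 6.1 Proof of Proposition 7 from Proposition 10

Apply Proposition 9 conditionally on $E$, $F$ and the marks, and set $G=F\cup R$. If (R0) fails, still sample $D_1,D_2$ as described there, and choose $G$ arbitrarily. The law of $G$ is close to $G_d(n)$. By Poisson splitting, $D=D_1\cup D_2$ has law $G(n,1-e^{-\varepsilon})$. It is independent of $(E,(x_i),K)$.

For $e\in D$, let $E_e'$ be a fresh $\mathrm{Exp}(1)$ variable conditioned to be at most $\varepsilon$. Define
$$\hat E_e=\begin{cases}E_e&\text{if }e\text{ meets }X\text{ or }E_e\le\lambda,\\ \lambda+E_e'&\text{otherwise, if }e\in D,\\ E_e+\varepsilon&\text{otherwise.}\end{cases}$$
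By memorylessness, the $\hat E_e$ are independent $\mathrm{Exp}(1)$ variables given $(x_i)$ and $K$. Set $U_e=1-e^{-\hat E_e}$.

Property (a) is (R1). Property (c) follows from (R3), since $\min(\hat E_e,\lambda)=\min(E_e,\lambda)$ for every $e$ and $1-e^{-\rho z}\le\rho(1-e^{-z})$.

For (b), consider an edge $e$ avoiding $X$. If $e\in D$ or $E_e\le\lambda$, then $U_e\le p+\varepsilon\le q_+(0.1)$. Otherwise (R2) gives an end $u$ with $\hat E_e\le E_u^{(d+h)}+2\varepsilon$.

Cover $\hat W_2$ by consecutive intervals of length $\varepsilon$. The number of entries of a row of $E$ in one interval is binomial with mean at most $n\varepsilon$, and so is each degree in $D$. Each exceeds $z=(k_+-d)/10$ with probability at most $(en\varepsilon/z)^z=n^{-\omega(1)}$. Weights outside $D$ do not decrease. So whp the rank of $\hat E_e$ in row $u$ is at most $d+h+4z\le k_+$. This proves (b). ∎

### 6.2 Revealing a regular graph

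It remains to prove Proposition 10. Let $\Gamma\sim G_d(n)$ be independent of the marks. We reveal edges of $\Gamma$, and $F$ denotes the graph revealed so far.

A *global step* reveals a uniform unrevealed edge. A *local step at $u$* reveals a uniform unrevealed edge at $u$. To *finish* $u$ is to make local steps at $u$ until $r_u=0$.

In each procedure below, the observed history has the same likelihood for every completion of $F$. So, given the history, $\Gamma$ is a uniform completion. The next edge is $e$ with probability
$$\frac{2\pi_e}{N}\ \text{ in a global step},\qquad\frac{\pi_e\mathbf 1_{u\in e}}{r_u}\ \text{ in a local step at }u.\tag{9}$$
By (5), Markov's inequality and a union bound, $F$ is pseudorandom throughout with probability at least $1-e^{-n/2}$.

**Reserved vertices.** First finish $x_1,\dots,x_K$ in order. We may assume $1\le K\le2n^{0.01}$. Compare this with the *ideal* procedure, in which $x_i$ takes its lightest pairs to vertices outside $\{x_1,\dots,x_i\}$, one at a time, until its degree is at least $d$. Each ideal step is uniform on at least $n/3$ candidates.

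In the true procedure put $c_v=d-r_v$. Then $\|c\|_1\le2Kd$, and $c_v\le K$ for every candidate $v$. Since $H_Gr=-H_Gc$, Lemma 8 applies with $\kappa=O(K/n)$. Thus $\pi_{x_iv}$ equals a quantity independent of $v$ times $1+O(c_v/d+K/n)$. The $\chi^2$-divergence of the true step from the ideal step is therefore
$$O\Big(\frac1n\sum_{v\text{ candidate}}\frac{c_v^2}{d^2}+\frac{K^2}{n^2}\Big)=O\Big(\frac{K^2}{dn}\Big).$$
When $F$ is not pseudorandom, the divergence is at most $n$. There are at most $Kd$ steps. By the chain rule, the relative entropy of the true procedure from the ideal one is $O(K^3/n)=o(1)$. By Pinsker's inequality, we can couple them to agree whp, using only weights that meet $X$.

Whp no link lies inside $X$. A pair inside $X$ is then among the $d$ lightest at one end exactly when it is among the $d$ lightest at the other. So the ideal procedure gives every reserved vertex its $d$ lightest pairs. This proves (R1).

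**Clocks.** Every later step is generated from the weights avoiding $X$. Regard $E_e$ as the initial value of a countdown clock. In step $i$, run the clock of each unrevealed pair at the speed given by (9), until one clock reaches zero. Reveal that pair, and let $\xi_i$ be the duration of the step. Any other observations between steps are sampled from their conditional law with fresh randomness.

The speeds sum to one. Memorylessness gives the following facts by induction.

* The history has the correct law.
* The $\xi_i$ are independent $\mathrm{Exp}(1)$ variables, independent of the history.
* Given the history and durations so far, the remaining clock values are independent $\mathrm{Exp}(1)$ variables.

For a revealed pair, $E_e$ equals the amount consumed from its clock. For an unrevealed pair, $E_e$ exceeds that amount.

### 6.3 Proof of Proposition 10 for $d\le L^{0.95}$

After the reserved vertices, make $\lfloor n/L\rfloor$ global steps and then finish all deficient vertices. Whp $N=dn-O(n/L)$ throughout, which gives (R0). Lemma 8 applies with $\kappa=O(d/n)$.

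Whp the global steps have total duration $(1+o(1))n/L$. During them every speed is at most $C/n^2$. An unrevealed pair whose ends both have positive residual degree has speed at least $c/(dn)^2$. Put $\rho=Cd^2/c$. Then $\log\rho=O(\log L)=o(s/d)$.

**Proof of (R3).** Let $uv\notin F$ avoid $X$. If $r_u$ and $r_v$ stay positive through the global steps, then by (1),
$$E_{uv}\ge\frac{c}{2nLd^2}\ge\hat q .$$
Otherwise let $u$ be the first of the two to reach residual degree zero. All its edges avoiding $X$ have weight at most $\rho E_{uv}$. So if $u$ has $j$ neighbours in $X$, at least $d+1-j$ pairs at $u$ avoiding $X$ have weight at most $\rho E_{uv}$.

If $j=0$, this gives (R3), as $k_-=d+1$. If $j\ge1$, the $j$ edges to $X$ are links, by (R1) and because $0\in W_8$. By Lemma 6(ii), $u$ is ordinary even when these $j$ weights are set to zero. Hence $\rho E_{uv}\ge\hat q$.

**Proof of (R2).** Edges revealed in global steps have weight $O(1/(nL))\le\lambda$.

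Let $\Xi_u$ be the time spent finishing a deficient vertex $u\notin X$. Whp $\Xi_u=O(L)$ for all such $u$. During this time every speed at $u$ is at most $(1+O(1/L))/n$. So the edges then revealed have weight at most $a_u=(\Xi_u+C)/n$.

All but $O(n/L)$ vertices $v$ have $r_v=d$ at the end. For these vertices the speed of $uv$ was $(1+O(1/L))/n$ while $u$ was being finished, so at least $a_u-O(1/n)$ was consumed from its clock. Given the race, the number of unrevealed pairs at $u$ that avoid $X$ and have weight at most $a_u$ is thus a sum of independent indicators with mean
$$n\cdot O(1/n)+O(n/L)\cdot O(L/n)=O(1).$$
Whp this number is $O(L/\log L)=o(h)$ for all $u$. Also, whp every vertex has at most two pairs to $X$ of weight $O(L/n)$. Hence $a_u<E_u^{(d+h)}$, which proves (R2). ∎

### 6.4 Proof of Proposition 10 for $d>L^{0.95}$

**The schedule.** Give the edges of $\Gamma$ independent $\mathrm{Exp}(1)$ *arrival times* $T_e$. These only define the schedule and are distinct from the weights $E_e$. Let $d_v(t)$ count the edges at $v$ with $T_e>t$. Put
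$$m(t)=de^{-t},\qquad w(m)=L^{0.3}\sqrt m,\qquad\beta=e^{-\sqrt L},$$
and define $t_*$ by $m(t_*)=L^{0.9}$.

Set $\sigma_v=0$ for reserved vertices and $\sigma_v=\zeta_v$ for the other deficient vertices. For all remaining vertices set
$$\sigma_v=\zeta_v+\inf\{t:|d_v(t)-m(t)|>w(m(t))\}.$$
Run until time $t_*$. At time $T_e$ observe the edge $e$; if it is new, this is a global step. At time $\sigma_v$ finish $v$.

The schedule depends only on the marks and past observations. All completions have the same number of unobserved edges, so they give the history equal likelihood, as Section 6.2 requires.

**Concentration.** Let $B(t)=\{v:\sigma_v\le t\}$. For $t\le t_*$ and an edge $e\ni v$, the probabilities
$$\beta_t=\Pr(v\in B(t)\mid\Gamma),\qquad\beta_t'=\Pr(v\in B(t)\mid\Gamma,\ T_e>t)$$
do not depend on $v$, $e$ or $\Gamma$.

Both are at most $\beta$. To see this, note that $e^td_v(t)$ is a martingale. The maximal form of Chernoff's bound shows that the deviation defining $\sigma_v$ occurs in a given unit time interval with probability at most $2e^{-cL^{0.6}}$. There are $O(L)$ such intervals. Conditioning on one edge changes $d_v$ by at most one, and being reserved or deficient has probability $o(\beta)$.

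By Lemma 3, for $m\ge L^{0.9}$, a read-2 sum of mean at most $2\beta m$ deviates from its mean by more than $w(m)$ with probability $n^{-\omega(1)}$. Indeed, the exponent in Lemma 3 is at least $cL^{1.25}$ if $m\le1/\beta$, and at least $c\beta^{-1/2}$ otherwise. We apply this to three sums.

* Given $\Gamma$, we get $|B(t)|=\beta_tn\pm w(n)$.
* Given $\Gamma$, we get $|N_\Gamma(u)\cap B(t)|=\beta_td\pm w(d)$.
* Condition also on the arrival times at $u$, and suppose $d_u(t)\le2m(t)$. The number of neighbours $v\in B(t)$ with $T_{uv}>t$ is $\beta_t'd_u(t)\pm w(m(t))$.

Whp these estimates hold for all $u$ and all $t$ in a grid of mesh $n^{-20}$ containing $0$ and $t_*$. Whp the arrival times are more than $n^{-10}$ apart. Because of the delays $\zeta_v$, whp the grid also separates all arrival times and positive finishing times in $[0,t_*]$. In particular, an unfinished vertex has $|d_u(t)-m(t)|\le w(m(t))+2$.

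Consider any step, at time $t$. Write $m=m(t)$, and let $B$ consist of the finished vertices and the vertex being finished, if there is one. We obtain
$$\begin{gathered}|B|\le2\beta n,\qquad|N_\Gamma(u)\cap B|=p|B|+O(w(d))\quad\text{for all }u,\\ r_u=(1-\beta'_t)m+O(w(m))\quad\text{for }u\notin B,\end{gathered}\tag{10}$$
where $\beta_t'$ is evaluated at the preceding grid point. The same estimates at time $t_*$ give (R0).

**Clock speeds.** For any completion $G$, the set $N_G(u)\cap B$ differs from $N_\Gamma(u)\cap B$ by at most one vertex. So $\|H_G\mathbf 1_B\|_\infty=O(w(d))$. Using (10), $H_G\mathbf 1=0$ and the $\ell^1$ bound on the rows of $H_G$, we get
$$\|H_Gr\|_\infty=O(m\,w(d)+d\,w(m))=O(d\,w(m)).$$
Since $N\sim mn$ and $\Delta\sim m$, Lemma 8 applies with $\kappa=O(\eta)$, where
$$\eta=w(m)/m\le L^{-0.15}.$$

In a global step, call the unrevealed pairs between unfinished vertices *eligible*. In a local step at $u$, call the unrevealed pairs from $u$ to unfinished vertices eligible. Ineligible pairs have speed zero. By Lemma 8 and (10), every eligible pair in step $i$ has speed $(1\pm C\eta_i)\omega_i$, where $1/\omega_i$ is the number of eligible pairs. Here $\omega_i=O(n^{-2})$ in global steps and $\omega_i=O(1/n)$ in local steps.

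For $u\notin X$, let $\mathcal I_u$ consist of the global steps made while $u$ is unfinished and the local steps at $u$. Define
$$a_u^\pm=\sum_{i\in\mathcal I_u}\xi_i\omega_i(1\pm C\eta_i).$$
Say that $v$ *precedes* $u$ if $v$ is finished while $u$ is still unfinished. If $v$ does not precede $u$, then
$$uv\in F\ \Rightarrow\ E_{uv}\le a_u^+,\qquad\qquad uv\notin F\ \Rightarrow\ E_{uv}>a_u^- .\tag{11}$$
The first bound also holds for every edge at $u$ revealed in a global step.

We next bound $a_u^+-a_u^-$. Each value of $N\le dn$ occurs in at most one step, so
$$\sum_{i\text{ global}}\omega_i\eta_i\le\frac C{n^2}\sum_{N\le dn}L^{0.3}\sqrt{n/N}=O(L^{0.3}\sqrt d/n).$$
By Markov's inequality, whp the global steps contribute at most $L^{0.35}\sqrt d/n$ to every difference $a_u^+-a_u^-$.

Finishing $u$ takes at most $2m$ steps, where $m=m(\sigma_u)$. Whp, for all $u$, their total duration is $O(m+L)$. They contribute $O(\eta(m+L)/n)=O((L^{0.3}\sqrt d+L^{0.85})/n)$. Hence whp, for all $u\notin X$,
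$$a_u^+-a_u^-=O(sL^{-0.15}/n),\qquad a_u^+\le(1+O(L^{-0.15}))\,a_u^- .\tag{12}$$

**Comparison with order statistics.** Let $Z_u$ count the vertices $v$ preceding $u$ for which $E_{uv}\in\hat W_2$ and $uv$ was not revealed in a global step. By Lemma 6, whp at most two of them are reserved.

When the finishing of any other vertex $v$ begins, an unrevealed pair $uv$ has a fresh exponential clock. This remains true given all weights at previously finished vertices, since those clocks never run again. So $E_{uv}\in\hat W_2$ has conditional probability $O(s/n)$. The contribution to $Z_u$ of the first $\lceil2\beta n\rceil$ such vertices is therefore dominated by a binomial variable of mean $O(\beta s)$. It follows that whp
$$Z_u\le z:=sL^{-0.1}\qquad\text{for all }u\notin X .$$

We claim that, for every $u\notin X$,
$$E_u^{(k_-)}\le a_u^+,\qquad a_u^-<E_u^{(d+h)},\qquad[a_u^-,a_u^+]\subseteq\hat W_2 .\tag{13}$$
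We use induction in the order of finishing, with the unfinished vertices last.

Consider a pair $uv$ not counted by $Z_u$. If $uv\in F$, its weight is at most $a_u^+$ or lies below $\hat W_2$. If $uv\notin F$, its weight exceeds $a_u^-$ or lies above $\hat W_2$. These statements follow from (11) for $u$ if $v$ does not precede $u$ or if $uv$ was revealed globally. Otherwise they follow from (R1) if $v\in X$, and from (11) and the induction hypothesis for $v$ if $v\notin X$.

The final degree of $u$ in $F$ is between $d-2L^{0.9}$ and $d$. So at least $d-3z\ge k_-$ entries of its row are at most $\max(a_u^+,\min\hat W_2)$. Likewise, at most $d+z<d+h$ entries are at most $\min(a_u^-,\max\hat W_2)$. Both $E_u^{(k_-)}$ and $E_u^{(d+h)}$ lie in $\hat W_1$, so the first two assertions of (13) follow. The third then follows from (12). This completes the induction.

Every pair avoiding $X$ has an end $u$ that is not preceded by the other end. Now (11), (12) and (13) give (R2), because $sL^{-0.15}/n=o(\varepsilon)$.

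They also give (R3), provided $a_u^+\le\rho a_u^-$ for all $u$. If $d=O(L)$, the second bound in (12) allows $\rho=1+O(L^{-0.15})$. If $d/L\to\infty$, then (13) gives $a_u^-\ge p/2$, and the first bound in (12) allows $\rho=1+O(L^{-0.15}s/d)$. In both cases $\log\rho=o(s/d)$. ∎

This proves Proposition 10, hence Proposition 7 and Theorem 1.
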